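\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fB}{\mathfrak{B}}\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fn}{\mathfrak{n}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\AS}{\mathrm{AS}}\newcommand{\Hom}{\mathrm{Hom}}

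\begin{document}

\begin{abstract}
We prove Beilinson's conjecture on zero--cycles over a global function field for abelian varieties of $GL_2$--type with a place of toric reduction, for their products, and for all products of Drinfeld modular curves. Equivalently, the Milnor $K$--groups attached to two or more such abelian varieties are torsion. The proof rests on a relation, modulo rational equivalence, between Frobenius and Hecke correspondences. We obtain it from a motivic form of the circle method.
\end{abstract}

\title[Milnor $K$--groups of abelian varieties]{Milnor $K$--groups of abelian varieties of $GL_2$--type over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

The homomorphism $\rho:K^M_n(A)\to CH^n(A,n)$ studied by Kerz and M\"uller-Stach \cite{KMS} describes higher Chow groups by symbols. Somekawa \cite{So} defined Milnor $K$--groups
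$$
K(F;G_1,\ldots,G_r)
$$
for semi--abelian varieties $G_i$ over a field $F$. For $G_i=\mathbb{G}_m$ one recovers $K^M_r(F)$. For Jacobians, the analogue of $\rho$ identifies this group with a summand of the group of zero--cycles on the product of the curves \cite{RS}.

Over a global field, $K^M_r$ is torsion for $r\ge2$ by Bass--Tate \cite{BT} and Garland. The same statement for abelian varieties is equivalent to Beilinson's conjecture \cite{Be} that the Albanese kernel of a smooth projective variety over a global field is torsion. In this paper we prove it for a large class of abelian varieties in positive characteristic.

Let $K$ be the function field of a curve over a finite field of characteristic $p$, and let $\ell\ne p$. We consider abelian varieties $A$ over $K$ with the following property.

\begin{itemize}
\item[$(*)$] Over some finite extension of $K$, the Galois representation $H^1(A_{\bar K},\overline{\Q}_\ell)$ is a direct sum of representations, each of which has dimension one, or has dimension two and infinite inertia at some place.
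\end{itemize}

Property $(*)$ is stable under products and isogenies. It holds for isotrivial abelian varieties and for all elliptic curves. It holds if $A$ has multiplication by a number field of degree $\dim A$ and does not have potentially good reduction everywhere. By \cite{Dr} it holds for the Jacobians of all Drinfeld modular curves.

The main result is the following.

\begin{theo}\label{main}
Let $A_1,\ldots,A_r$ be abelian varieties over $K$ satisfying $(*)$, with $r\ge2$. Then $K(K;A_1,\ldots,A_r)$ is torsion.
\end{theo}

The $A_i$ may be simple of arbitrarily large dimension, and they may coincide. The consequences for zero--cycles are these.

\begin{coro}\label{alb}
Let $X$ be an abelian variety over $K$ satisfying $(*)$, or a product of smooth projective curves whose Jacobians satisfy $(*)$. Then the Albanese kernel of $X$ is torsion, and $CH_0(X)_\Q$ has finite dimension.
\end{coro}

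{\em Proof.} For the first claim we may pass to $\bar K$. For a product of curves, $CH_0(X)_\Q$ is the sum of the groups $K(\bar K;J_{i_1},\ldots,J_{i_s})_\Q$ \cite{RS}, and the Albanese kernel consists of the terms with $s\ge2$. For an abelian variety, the Albanese kernel is spanned by the Pontryagin powers $(\log[a])^{*s}$ with $s\ge2$. The square $(\log[a])^{*2}$ is the image of the symbol $\{a,a\}$. The second claim follows from the Lang--N\'eron theorem. \hfill$\Box$

\medskip
In particular Beilinson's conjecture holds for all products of Drinfeld modular curves, over every finite extension of $K$. These include non--isotrivial varieties of general type in every dimension.

\begin{coro}
Let $p\neq2$ and let $S$ be the Kummer surface of an abelian surface $A$ over $K$ satisfying $(*)$. Then $CH_0(S)_\Q=\Q$.
\end{coro}

{\em Proof.} $CH_0(S)_\Q$ is the part of $CH_0(A)_\Q=\Q\oplus A(K)_\Q$ fixed by $-1$. \hfill$\Box$

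\medskip
For constant varieties these statements follow from Soul\'e's Frobenius argument \cite{Sou}; see Kahn \cite[Cor.~2]{Ka}. Broe \cite{Br1,Br2} has proved the Beilinson--Bloch conjecture for certain other varieties over function fields, some of them non--isotrivial. Over number fields Gazaki and Love \cite{GL} have shown that many individual symbols are torsion. Our method gives nothing over number fields, or for abelian varieties that fail $(*)$.

As in \cite{Sou}, we show that Frobenius satisfies a polynomial equation. We do this on a fibre product of two Drinfeld modular curves, and the polynomial is a Rankin--Selberg $L$--function times one local factor (Theorem \ref{rel}). The relation is the trace of a correspondence on a motive which we prove to be zero (Theorem \ref{van}).

Several ideas are borrowed. Special cycles as traces come from Feng--Yun--Zhang \cite{FYZ} and Feng--Khan \cite{FK}. The motive of section 1.3 is a form of the sheaves used by Laumon \cite{Lau} and by Lysenko \cite{Ly} in the geometric Rankin--Selberg method. Section 2 is modelled on the Kloosterman circle method for a quadric \cite{HB,Get}, and its easy case $e=1$ on Godement--Jacquet \cite{GJ}. The rank one prototype of our relation is Anderson's \cite{An}. The last step follows Bloch and Srinivas \cite{BS}.

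\section{Symbols and motives}

Throughout, $k=\mathbb{F}_q$, $B$ is a smooth projective geometrically connected curve over $k$, and $K=k(B)$. Chow groups and motives have coefficients in $\Lambda=\overline{\Q}$. We fix embeddings $\Lambda\subset\overline{\Q}_\ell\cong\mathbb{C}$.

\subsection{The Milnor--Chow map for Jacobians}

For curves $C_i$ with Jacobians $J_i$, the symbol map is a functorial isomorphism \cite{RS}
$$
K(K;J_1,\ldots,J_r)\otimes\Lambda\;\cong\;CH^r\bigl(h^1(C_1)\otimes\cdots\otimes h^1(C_r)\bigr).
$$
The left side is generated by norms of symbols, so it suffices to prove Theorem \ref{main} for $r=2$ and all $K$. By a norm argument we may also replace $K$ by finite extensions.

Let $\sM$ be a summand of some $h^1(C)$, with $\ell$--adic realization $\cF$. We call $\sM$ {\em constant} if it is a summand of $h^1(C_0)$, for a curve $C_0$ over $k$, on which the Frobenius of $C_0$ acts by a scalar. We call $\sM$ {\em special} if
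\begin{itemize}
\item $\cF$ has rank two and $\det\cF=\overline{\Q}_\ell(-1)$;
\item at some point $\infty\in B(k)$, inertia acts unipotently and non--trivially, and Frobenius acts trivially on the inertia invariants.
\end{itemize}
In that case $\cF$ is geometrically irreducible, because it is geometrically semisimple \cite{De}. Its Frobenius traces are real.

\begin{lem}\label{split}
If $A$ satisfies $(*)$, then over a finite extension $h^1(A)$ is a sum of constant and special motives.
\end{lem}

{\em Proof.} By Zarhin's theorem (see \cite{MB}, which includes $p=2$), $h^1(A)$ is a sum of motives with irreducible realizations. A summand of rank one belongs to a factor of $A$ with complex multiplication, which is isotrivial up to isogeny by Grothendieck's theorem.

For a summand of rank two, extend $K$ so that the reduction is semistable, the place with infinite inertia is rational, and $\det\cF$ is geometrically constant. The Frobenius eigenvalues at that place are $\zeta$ and $q\zeta$, with $\zeta$ a root of unity. A constant field extension makes $\zeta=1$. \hfill$\Box$

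\medskip
Two constant motives are covered by \cite[Cor.~2]{Ka}. So we have to prove
\begin{equation}\label{goal}
CH^2(\sM_1\otimes\sM_2)=0\qquad\text{for $\sM_1$ special and $\sM_2$ special or constant.}
\end{equation}

\subsection{Motivic sheaves}

We use constructible Beilinson motives with their six operations and $\ell$--adic realization \cite{CD1,CD2}, and their extension to Artin stacks \cite{Kh}. A constructible motive that vanishes at all geometric points is zero.

Fix a non--trivial character $\chi$ of $k$. For a function $g$, let $\AS(g)$ be the Artin--Schreier motive with trace function $\chi\circ g$. We have $\Gamma_c(V,\AS(g))=0$ whenever $\mathbb{G}_a$ acts freely on $V$ by translations which change $g$ by a non--zero linear form.

\smallskip
{\em Weights} \cite{He,Bo}. Motives of weight $\le0$ are stable under $f^*$ and $f_!$, and motives of weight $\ge0$ under $f^!$ and $f_*$. Both classes are stable under summands, smooth pull--back, $(1)[2]$, and tensoring with $\AS(g)$. A motive in both classes is called {\em pure}; an example is $f_*\one$ for $f$ proper with smooth source. If $P$ has weight $\le0$ and $P'$ has weight $\ge0$, then $\Hom(P,P'[1])=0$.

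\begin{lem}\label{ext}
\begin{enumerate}
\item If $P$ has weight $\le0$ and $P'$ has weight $\ge0$, then every morphism $P\to P'$ defined over an open subscheme extends.
\item The Fourier transform on a vector bundle preserves purity.
\end{enumerate}
\end{lem}

{\em Proof.} (1) Let $i$ be the closed complement. The obstruction lies in $\Hom(i^*P,i^!P'[1])=0$.

(2) The transform defined with $!$ preserves weight $\le0$, and the one defined with $*$ preserves weight $\ge0$. Let $\mathrm{FT}_!$ be the transform in the opposite direction for $\chi^{-1}$, and let $n$ be the rank. After twisting by $(n)[2n]$, the first is the inverse of $\mathrm{FT}_!$ and the second is its right adjoint. So the two are isomorphic. \hfill$\Box$

\smallskip
{\em Traces} \cite{Ci,FK}. Let $(c_1,c_2):C\to X\times X$ be a correspondence of separated $k$--schemes of finite type. A morphism $c_1^*\cK\to c_2^!\cK(-d)[-2d]$ has a trace in $CH_d(\mathrm{Fix})$. Traces commute with proper push--forward, with realization, and with Gysin restriction on $C$.

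We also use the following case of Varshavsky's theorem on contracting correspondences \cite[\S2.1]{V1}. Let $d=0$, and consider a fixed point at which $c_2$ is unramified and $c_1$ factors through Frobenius. Then the $\ell$--adic local term is the trace on the stalk.

We write $F$ for the $q$--Frobenius. We identify $F^*\cK$ with $\cK$ using invariance under universal homeomorphisms.

\subsection{The motive $\cS_n$}

Let $\cC_n$ be the stack of pairs of torsion sheaves of length $n$ on $B$ which have the same divisor. Let $\tilde\cC_n$ classify such pairs together with a composition series of each, the two series having the same sequence of supports. Then $\tilde\cC_n$ is smooth of dimension $-n$, and $\pi:\tilde\cC_n\to\cC_n$ is proper. Over the dense open set of reduced divisors, $\pi$ is an $S_n$--torsor.

By the dimension formula for Steinberg varieties, the fibres of $\tilde\cC_n\times_{\cC_n}\tilde\cC_n$ over $B^n\times_{\mathrm{Sym}^nB}B^n$ have dimension at most $-2n$. So every component of top dimension meets the reduced locus. Since $\mathrm{End}(\pi_*\one)$ is spanned by these components, the generic action of $S_n$ extends uniquely to $\pi_*\one$. Put
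$$
\cS_n=(\pi_*\one)^{S_n}.
$$

\begin{lem}\label{S}
\begin{enumerate}
\item On a scheme smooth over $\cC_n$, the motive $\cS_n$ is pure, and an endomorphism which is the identity on a dense open set is the identity.
\item For sums of pairs with disjoint supports, $\cS_{n+m}=\cS_n\boxtimes\cS_m$. Where both torsion sheaves are cyclic, $\cS_n=\one$.
\item Consider a $k$--point given by the cokernels of two maps $\psi_1,\psi_2$ of rank two bundles. The trace of Frobenius on $\cS_n$ is $\prod_\fp\sum_{j=0}^{m_\fp}|\fp|^{2j}$, where $m_\fp$ is the largest integer such that $\psi_1\equiv\psi_2\equiv0\bmod\fp^{m_\fp}$.
\end{enumerate}
\end{lem}

{\em Proof.} (1) follows from the description of the endomorphisms, which persists after smooth base change.

(2) Over the disjoint locus, $\tilde\cC_{n+m}$ is induced from $S_n\times S_m$. Over the cyclic locus, $\pi$ is a base change of $B^n\to\mathrm{Sym}^nB$.

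(3) The Springer fibre of Jordan type $(n-m,m)$ has cohomology $V_{(n-j,j)}(-j)$ in degree $2j$ for $0\le j\le m$, where $V_\lambda$ is the irreducible representation of $S_n$. Take invariants in the tensor product of two such spaces, and use (2). \hfill$\Box$

\section{A vanishing theorem}

The result of this section is Theorem \ref{van}. It expresses, without automorphic forms, that certain $L$--series are polynomials.

\subsection{Modifications}

Let $e\in\{1,2\}$, and let $i$ run from $1$ to $e$. We fix:
\begin{itemize}
\item points $\infty_i\in B(k)$, which may coincide, and three further distinct points $x,x',x''\in B(k)$;
\item a finite set $\Sigma$ of closed points containing $\infty_i,x',x''$ but not $x$;
\item effective divisors $\fn_i$ with support $\Sigma\setminus\{\infty_i\}$ and multiplicity one at $x'$.
\end{itemize}
Put $U=B\setminus(\Sigma\cup\{x\})$. If $e=1$, the point $x$ is omitted.

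An {\em $i$--bundle} is a rank two bundle $\cE$ on $B$ with a trivialization on $\fn_i$ and a line in the fibre at $\infty_i$. The line defines an $i$--bundle $\Pi\cE$ with $\cE\subset\Pi\cE\subset\Pi^2\cE=\cE(\infty_i)$. A {\em modification} $\psi:\cE'\to\cE$ is a map which is an isomorphism near $\Sigma$ and respects the lines and the trivializations. Its divisor is that of $\det\psi$.

Fix a constant $c$. Let $\fB^d$ classify $e$--tuples consisting of an $i$--bundle of degree $d$ for each $i$, with no line subbundle of degree greater than $d/2+c$. We take the multiplicity of $x''$ in the $\fn_i$ so large that $\fB^d$ is a smooth quasi--projective scheme \cite[Prop.~3.2]{V2}.

For an integer $N$, let
$$
f:X\to\fB^{-N}\times\fB^0
$$
classify modifications $\psi_i:\cE_i'\to\cE_i$ with a common divisor, with one exception: at $x'$ the matrix of $\psi_1$ is $\left(\begin{smallmatrix}1&\nu\\0&1\end{smallmatrix}\right)$, for an arbitrary $\nu\in\mathbb{A}^1$. The scheme $X$ is smooth if $e=1$, and smooth over $\cC_N$ if $e=2$.

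If $e=1$, put $\cS=\Phi=\one$. If $e=2$, let $\cS$ be the pull--back of $\cS_N$, and define $\Phi$ as follows. Consider pairs $(w,L)$, where $w:\cE_1|_x\to\cE_1'|_x$ is an isomorphism and $L\subset\cE'_2|_x$ is a line with $\psi_2(L)\ne0$. Then $\Phi$ is the $!$--push--forward of $\AS(\mathrm{tr}(w\psi_1|_x))$ from the space of these pairs to $X$. In both cases put
$$
\cK=\cS\otimes\Phi\otimes\AS(\nu).
$$

\begin{theo}\label{van}
For all sufficiently large $N$ one has $f_!\cK=0$.
\end{theo}

We check this at a geometric point of $\fB^{-N}\times\fB^0$ with non--empty fibre. Below, $O(1)$ denotes a bound independent of $N$ and of the point.

Let $e=1$. The fibre is cut out in $\Hom(\cE_1',\cE_1)$ by conditions on jets along a fixed divisor. For large $N$ all jets occur, so the fibre is an affine bundle over a variety with a factor $\mathbb{A}^1$ given by $\nu$. This proves the theorem for $e=1$.

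From now on $e=2$. By base change we may fix $(w,L)$ as well.

\subsection{Coordinates}

Choose line subbundles $\cA_i\subset\cE_i'$ of degree $-N/2+O(1)$, with $\cA_2|_x=L$. For some $m=O(1)$, the sheaf $\cB_i=(\cE_i'/\cA_i)(-mx'')$ lifts to $\cE_i'$. So $\psi_i$ is given by two columns $u_i:\cA_i\to\cE_i$ and $v_i:\cB_i\to\cE_i$. Put
$$
\cU=\bigoplus_i\cA_i^{-1}\otimes\cE_i,\qquad\cV=\bigoplus_i\cB_i^{-1}\otimes\cE_i .
$$
All slopes of $\cU$ and $\cV$ are $N/2+O(1)$.

Since the fibre is non--empty, the two line bundles $(\cA_i\cB_i)^{-1}\det\cE_i$ are isomorphic. We identify them with one line bundle $\cD$, normalizing the isomorphism by the trivializations at $x''$. The pairing
$$
\langle u,v\rangle=u_1\wedge v_1-u_2\wedge v_2,\qquad\cU\otimes\cV\to\cD,
$$
is perfect. The maps $\psi_1$ and $\psi_2$ have the same divisor exactly when $\langle u,v\rangle=0$.

The remaining conditions are that $(u,v)$ comes from maps on the $\cE'_i$ with the required behaviour at $\Sigma$, and that $u_2(x)\ne0$. They say that $(u,v)|_Z$ lies in a certain variety $J$ of jets. Here $Z$ is a divisor of degree $O(1)$, with support $\Sigma\cup\{x\}$ and multiplicity one at $x$ and $x'$. Let
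$$
R=\{(u,v)\in H^0(\cU)\times H^0(\cV):\ (u,v)|_Z\in J\}.
$$
On $R$, the section $u$ vanishes at no point of $Z$, both $u_i$ are non--zero at $x''$, and $u_1\wedge v_1\ne0$.

Trivialize the line bundles at $x$. The phase is then
$$
\varphi=\nu+\mathrm{tr}(w\psi_1|_x)=\nu+\lambda(u_1(x))+\xi\wedge v_1(x),
$$
for a linear form $\lambda$ and a vector $\xi$ on $\cE_1|_x$. We have $\lambda(\xi)\ne0$, because $w$ is invertible.

Extend $\cS$ by zero from $\{\langle u,v\rangle=0\}$ to $R$. We must show that $\Gamma_c(R,\cS\otimes\AS(\varphi))=0$.

\subsection{A second model}

Let $m'$ be very large, depending on $N$. Write
$$
\cB_i^\sharp=\cB_i(-m'x''),\quad\cV^\sharp=\cV(m'x''),\quad\cD^\sharp=\cD(m'x''),\quad\cM=\Omega_B\otimes(\cD^\sharp)^{-1}.
$$
Let $P$ classify triples $(\cG,s,\tilde u)$, where
\begin{itemize}
\item $\cG$ is a rank two bundle with an isomorphism $\det\cG\cong\cM$;
\item $s:\cM\to\cG$ is non--zero;
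\item $\tilde u:\cU^\vee\to\cG/s\cM$ is a map such that both components of $u=s\wedge\tilde u\in H^0(\cU)$ are non--zero.
\end{itemize}
Pulling back $\cG$ along $\tilde u$ gives a class
$$
\eta\in\mathrm{Ext}^1(\cU^\vee,\cM)=H^0(\cV^\sharp)^\vee .
$$
Let $\cT$ be the $!$--push--forward of $\AS(\eta(v))$ from $P\times H^0(\cV^\sharp)$ to the space of pairs $(u,v)$.

\begin{prop}\label{summand}
On $R$, the motive $\cS$ is a direct summand of $\cT(n)[2n]$, where $n=h^0(\cD^\sharp)$.
\end{prop}

{\em Proof.} Keep $\cA_i$ and $\cB_i^\sharp$ fixed. Let $\cE_1$, $\cE_2$ and the isomorphism of the two bundles $\cD^\sharp$ vary in a smooth chart of their moduli stack, near the given point. We may assume on this chart that
$$
H^1(\cU)=H^1(\cV^\sharp)=0,\qquad\Hom(\Lambda^2\cU^\vee,\cM)=0 .
$$
All spaces in this proof are taken over the chart, and we assume $u_1,u_2\ne0$.

\smallskip
{\em $P$ is smooth.} Pairs $(\cG,s)$ are bundles $\cG^\vee$ with a non--zero section. They determine $\cD^\sharp$, and hence $\det\cE_i$. It remains to choose $\cE_i$ with this determinant, together with the component $\tilde u_i:\cA_i\otimes\cE_i^\vee\to\cG/s\cM$, which is generically non--zero.

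In each step, the obstruction to deforming the map lies in $H^1$ of a sheaf of homomorphisms. The trace--free endomorphisms of the bundle surject generically onto that sheaf, hence they surject on $H^1$. So the obstruction can be removed by deforming the bundle.

\smallskip
{\em The map $(u,\eta)$ on $P$ is proper.} The class $\eta$ defines an extension $\cW$ of $\cU^\vee$ by $\cM$. It has no automorphisms, since $\Hom(\cU^\vee,\cM)=H^1(\cV^\sharp)^\vee=0$. A point of $P$ with class $\eta$ is the same as a generically surjective map $g:\cW\to\cG$, with $\det\cG\cong\cM$, such that the restriction $u$ of $\Lambda^2g$ to $\cM\otimes\cU^\vee$ has non--zero components.

The rank two subsheaves of $\cW^\vee$ with determinant $\cM^{-1}$ form a projective scheme. The restriction map $\Hom(\Lambda^2\cW,\cM)\to H^0(\cU)$ is injective, so this scheme maps to $\mathbb{P}(H^0(\cU))$. The map $P\to\{(u,\eta)\}$ is a base change of that proper map.

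Now $\cT$ is the Fourier transform of $(u,\eta)_*\one$. By Lemma \ref{ext} it is pure.

\smallskip
{\em Comparison.} Restrict to the open set $u_1\wedge v_1\ne0$, and let $Q$ be the closed subscheme $\langle u,v\rangle=0$. It is smooth over the space of pairs of inclusions $\cA_i\oplus\cB_i^\sharp\subset\cE_i$ with a common divisor. The cokernels therefore define a smooth map from $Q$ to the appropriate stack $\cC_{n'}$. Let $\cS^\sharp$ be the pull--back of $\cS_{n'}$. It is pure, and so is its extension by zero.

Consider the open set where $u$ has no zeros and $u_1\wedge v_1$ has reduced divisor. It meets $Q$ in a dense open subset, on which $\cS^\sharp=\one$. Over it $\cG/s\cM=\mathcal{O}$, a point of $P$ is a class $\theta\in H^1(\cM)=H^0(\cD^\sharp)^\vee$, and $\eta(v)=\theta\langle u,v\rangle$. So $\cT(n)[2n]=\one_Q=\cS^\sharp$ on this open set.

By Lemma \ref{ext}, this isomorphism and its inverse both extend. The composite $\cS^\sharp\to\cT(n)[2n]\to\cS^\sharp$ is the identity by Lemma \ref{S}(1).

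Finally, on $R$ the cokernels defining $\cS^\sharp$ are the sums of the $\mathrm{coker}\,\psi_i$ with cyclic sheaves supported at $x''$. So $\cS^\sharp|_R=\cS$ by Lemma \ref{S}(2). \hfill$\Box$

\subsection{End of the proof of Theorem \ref{van}}

It remains to show that $\Gamma_c(R,\cT\otimes\AS(\varphi))=0$. We ignore Tate twists and shifts. Put $\cM^+=\cM(Z+m'x'')$; its degree is $-N+O(1)$.

Over $R$ the map $s$ does not vanish on $Z$. So the push--out $\cG^+$ of $\cG$ along $\cM\to\cM^+$ is a bundle. It has determinant $\cM^+$ and a map $s:\cM^+\to\cG^+$, with the same quotient as before. Giving $\cG$ inside $\cG^+$ is the same as giving a retraction of $s$ along $Z+m'x''$. Let $r:\cG^+|_Z\to\cM^+|_Z$ be its restriction to $Z$.

For large $N$ we have $H^1(\cV(-Z))=0$. We integrate first over the $v$ with given jet $v_Z$. These form a torsor under $H^0(\cV(-Z))$, whose dual is $\mathrm{Ext}^1(\cU^\vee,\cM^+)$. The integral restricts us to the locus where $\tilde u$ lifts to a map
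$$
\hat u:\cU^\vee\to\cG^+ .
$$
The lift is unique. On this locus Serre duality gives $\eta(v)=\pm\mathrm{Res}_Z\langle r\hat u,v\rangle$. This depends on the retraction only through $r$, and the remaining choices form an affine space.

We are left with the cohomology with compact supports of the space of
$$
(\cG^+,s,r,\hat u,v_Z)\quad\text{with}\quad rs=\mathrm{id},\quad\bigl((s\wedge\hat u)|_Z,v_Z\bigr)\in J,
$$
with coefficients in $\AS(\Theta)$, where $\Theta=\pm\mathrm{Res}_Z\langle r\hat u,v_Z\rangle+\varphi$. We split this space into an open and a closed part.

\smallskip
{\em Case 1: $H^0(\cG^+\otimes\Omega_B(Z))=0$.} Fix $\cG^+$, $r$, $\hat u$ and $v|_{Z-x}$. The value $v(x)$ is unconstrained, and $\Theta$ is affine linear in it. The integral over $v(x)$ vanishes unless $r\hat u(x)$ is a certain non--zero multiple of $(\xi,0)$. Assume that it is.

We have $\mathcal{H}om(\cM^+,\cG^+)=(\cG^+)^\vee$, and $H^1((\cG^+)^\vee(-Z))=0$ by duality. So there is a map $s':\cM^+\to\cG^+$ which vanishes on $Z-x$ and whose value at $x$ spans the kernel of $r$.

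Replace $s$ by $s+ys'$, with $y\in\mathbb{A}^1$. This preserves $rs$ and the jet of $u=s\wedge\hat u$ on $Z-x$. It changes $u(x)$ by a non--zero constant times $y(\xi,0)$, so it preserves $u_2(x)$. Hence all conditions are preserved, while $\Theta$ changes by a non--zero constant times $y\lambda(\xi)$. The integral over $s$ is zero.

\smallskip
{\em Case 2: $H^0(\cG^+\otimes\Omega_B(Z))\ne0$.} Fix $\cG^+$, $s$ and $r$. There is a line subbundle $\cN\subset\cG^+$ of degree at least $-O(1)$. Then $\cG^+/\cN$ has degree at most $-N+O(1)$, whereas the slopes of $\cU^\vee$ are $-N/2+O(1)$. So for large $N$ the map $\hat u$ factors through $\cN$, and $H^0(\cU\otimes\cN)$ surjects onto the jets along $Z$.

The conditions and the phase depend only on $(\hat u|_Z,v_Z)$, so we may integrate over these jets instead. Let $\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$ act on $\cE_1|_{x'}$, and through it on $\hat u(x')$ and $v(x')$. This preserves the conditions and the pairing $\langle r\hat u,v_Z\rangle$, and it replaces $\nu$ by $\nu+y$. So this integral is zero as well. \hfill$\Box$

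\section{Frobenius and Hecke correspondences}

\subsection{The relation}

For a $k$--scheme $S$, let $\sigma$ be the endomorphism $\mathrm{id}\times F$ of $B\times S$. Let $M_i$ classify $i$--bundles $\cE$ of a fixed degree, together with a modification
$$
\tau:\sigma^*\cE\to\Pi\cE
$$
whose divisor is a point $z\in U$, called the {\em leg}. The functor $\Pi$ identifies the spaces for different degrees.

By Drinfeld's dictionary \cite{BlSt}, $M_i\to U$ is the moduli scheme of rank two Drinfeld modules with pole $\infty_i$ and level $\fn_i$. It is a smooth affine surface over $k$. A non--zero map between such objects which commutes with $\tau$ is an isogeny, so it is injective.

We choose the constant $c$ so large that the bundles of all these Drinfeld modules satisfy the bound in section 2.1. This can be done independently of the level. Let $Y=M_1$ if $e=1$, and $Y=M_1\times_UM_2$ if $e=2$.

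For a closed point $\fp\notin\Sigma$, let $T_\fp(n)$ be the Hecke correspondence which sends $\cE$ to the sum of its $\tau$--stable subsheaves of colength $n\deg\fp$ supported at $\fp$. It is zero for $n<0$. Let $S_\fp$ send $\cE$ to $\cE(-\fp)$. Let $W$ be the sum over $\nu\in k$ of $\chi(\nu)$ times the automorphism of $M_1$ given by $\left(\begin{smallmatrix}1&\nu\\0&1\end{smallmatrix}\right)$ at $x'$.

We define correspondences $H_n$ on $Y$ by generating series. For $e=1$,
$$
\sum_nH_nt^n=W\prod_{\fp\in U}\sum_nT_\fp(n)\,t^{n\deg\fp}.
$$
For $e=2$, put $A_0=q$, $B_0=q+1$, and for $n\ge1$
\begin{align*}
A_n&=-q(q-1)\bigl(T_x(n)-q^2S_xT_x(n-2)\bigr),\\
B_n&=q\bigl(T_x(n)-S_xT_x(n-2)\bigr).
\end{align*}
Then $\sum_n H_nt^n$ is the product of $W\otimes1$, of $\sum_nA_n\otimes B_n\,t^n$, and of the following series for all $\fp\in U$:
\begin{equation}\label{euler}
\Bigl(\sum_j|\fp|^{2j}(S_\fp\otimes S_\fp)^j\,t^{2j\deg\fp}\Bigr)\Bigl(\sum_nT_\fp(n)\otimes T_\fp(n)\,t^{n\deg\fp}\Bigr).
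\end{equation}

Let $Y_0\subset Y$ be obtained by removing the fibres over the closed points of $U$ of degree at most $N+1$.

\begin{theo}\label{rel}
For all sufficiently large $N$,
$$
\sum_{j=0}^NH_{N-j}\circ F^j=0\qquad\text{in }CH_{e+1}(Y_0\times Y_0).
$$
\end{theo}

\subsection{Proof of Theorem \ref{rel}}

{\em Step 1: a correspondence on $X$.} Let $\fH^d$ classify $\cE^0,\cE\in\fB^d$ together with modifications $\tau_i:\cE_i^0\to\Pi\cE_i$ whose common divisor is a point of $U$. The projection to $\cE^0$ is smooth of relative dimension $e+1$. The locus $\cE^0=F(\cE)$ in $\fH^d$ is $Y$.

Let $C$ classify $\tau\in\fH^0$ and $\tau'\in\fH^{-N}$, with legs $z$ and $z'$, together with two points $\psi^0:\cE'^0\to\cE^0$ and $\psi:\cE'\to\cE$ of $X$ such that
$$
\tau\psi^0=\psi\tau' .
$$
Let $p_0,p_1:C\to X$ be given by $\psi^0$ and $\psi$.

Let $C^\circ\subset C$ be the open set where $z$ and $z'$ are simple points of the divisor of $\tau\psi^0$. On $C^\circ$, the pair $(\psi,\tau')$ is determined by $(\psi^0,\tau)$ and the choice of the simple point $z'$. So $p_0$ is smooth of relative dimension $e+1$ there.

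On $C^\circ$, Lemma \ref{S}(2) identifies both $p_0^*\cS$ and $p_1^*\cS$ with the pull--back of $\cS_{N+1}$ by the cokernels of $\tau\psi^0$ (for $e=1$ all three are $\one$). By Lemma \ref{ext}, this isomorphism extends to a morphism
$$
p_1^*\cS\to p_0^!\cS(-e-1)[-2e-2]
$$
on $C$. The two pull--backs of $\Phi\otimes\AS(\nu)$ agree, since $\tau$ and $\tau'$ are isomorphisms at $x$ and $x'$. We obtain a cohomological correspondence on $\cK$, supported on $(F\circ p_1,p_0)$.

\smallskip
{\em Step 2: compactification.} For large $N$, the maps $(\psi_i)$ which respect the lines at the $\infty_i$ form a vector bundle over $\fB^{-N}\times\fB^0$. Let $\bar X$ be the closure of $X$ in its projective completion, with points $(\psi:\zeta)$. If $e=2$, the equation $\det\psi_1=\det\psi_2$ holds on $\bar X$.

Define $\bar C$ by the condition $(\tau\psi^0:\zeta^0)=(\psi\tau':\zeta)$. It is proper over $\fH^0\times\fH^{-N}$, and $p_0^{-1}(X)=p_1^{-1}(X)=C$ as sets. So the cohomological correspondence extends to the extension by zero of $\cK$.

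By Theorem \ref{van}, its push--forward to $\fB^{-N}\times\fB^0$ is a correspondence on the zero motive. Therefore the image of its trace in $CH_{e+1}(Y\times Y)$ is zero. We compute this trace over the locus where $(\cE,\tau)$ lies in $Y_0$.

\smallskip
{\em Step 3: fixed points.} After rescaling, a fixed point of $\bar C$ is a non--zero tuple of maps $\psi_i$ commuting with $\tau$. Each $\psi_i$ is zero or injective, and for $e=2$ the determinants agree. So all $\psi_i$ are injective.

Their common divisor $D$ has degree $N$ and satisfies $D+z'=F(D)+z$. The Frobenius orbit of $z$ has more than $N+1$ elements. It follows that for a unique $j$,
$$
z'=F^j(z),\qquad D=z+F(z)+\cdots+F^{j-1}(z)+D_0,
$$
where $D_0$ is a $k$--rational divisor of degree $N-j$ disjoint from that orbit. In particular $z$ and $z'$ are simple points of $D+z'$.

At the points $z,\ldots,F^{j-1}(z)$, the equation $\tau\,\sigma^*\psi=\psi\tau'$ forces successively that the image of $\psi$ agrees with that of $\tau^j:\Pi^{-j}\sigma^{j*}\cE\to\cE$. So $\psi$ is $\tau^j$ composed with an isogeny of divisor $D_0$. Conversely, all such composites that lie in $X$ are fixed.

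Thus the fixed locus is quasi--finite over $Y_0$. Its part in $X$ consists of the correspondences $F^j$ followed by a Hecke correspondence of degree $N-j$ and a unipotent change of level at $x'$. With reduced structure, these are \'etale over $Y_0$.

\smallskip
{\em Step 4: multiplicities.} Take a general $\bar k$--point of a component, lying over $y\in Y_0$. Near $y$, choose $g:\fH^0\to\mathbb{A}^{e+1}$ with $g(y)=0$ such that $(\cE^0,g)$ is \'etale. Since $dF=0$, the restriction $g|_Y$ is \'etale at $y$.

Restrict the cohomological correspondence to $g=0$ by the Gysin map. The resulting local term is the multiplicity of the component times a positive integer, and this integer is $1$ for components in $X$.

On the slice, $p_0$ is unramified at the fixed point, because $z'$ is a simple point of $D+z'$. By Varshavsky's theorem the local term is the trace on the stalk. It is therefore zero for components in $\bar X\setminus X$.

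At a point of $X$, the map $\tau$ gives a $k$--structure to the restrictions of $\psi$ at $D_0$, $x$ and $x'$. The points $F^h(z)$ contribute nothing, by Lemma \ref{S}(2). So the multiplicity is the product of the trace functions of $\AS(\nu)$, $\cS$ and $\Phi$.

The first factor gives $W$. For $e=2$, Lemma \ref{S}(3) gives \eqref{euler} at the points of $U$. At $x$ the trace function of $\Phi$ is a product $\Phi_1(\psi_1|_x)\,\Phi_2(\psi_2|_x)$, whose values depend only on the ranks:
$$
\begin{array}{c|ccc}
\text{rank}&2&1&0\\\hline
\Phi_1=\sum_{w\in GL_2(k)}\chi(\mathrm{tr}\,w\psi_1)&q&-q(q-1)&(q^2-1)(q^2-q)\\
\Phi_2=\#\{L:\psi_2(L)\ne0\}&q+1&q&0
\end{array}
$$
Where $\Phi_2\ne0$, the factor of $\cS$ at $x$ is $1$. The isogenies vanishing at $x$ are counted by $S_xT_x(n-2)$. This yields $A_n\otimes B_n$. \hfill$\Box$

\section{Proof of Theorem \ref{main}}

We prove \eqref{goal}. Put $e=2$ if $\sM_2$ is special, and $e=1$ if it is constant. For $i\le e$, let $\cF_i$ and $\infty_i$ belong to $\sM_i$.

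Extend the constant field so that there are two more rational points $x',x''$ of good reduction. Let $\Sigma$ consist of these and the bad places. If $e=2$ and the $\cF_i$ are geometrically isomorphic, they differ by a constant character of order at most two. In that case we may assume $\cF_1=\cF_2$.

\subsection{The local factor}

Let $e=2$. For a rational point $x\notin\Sigma$, let $a_n$ and $a_n'$ be the traces of Frobenius at $x$ on $\mathrm{Sym}^n\cF_1$ and $\mathrm{Sym}^n\cF_2$, with $a_{-1}=a'_{-1}=0$. Put
$$
Z_x(t)=q(q+1)-q^2(q-1)\sum_{n\ge1}(a_n-q^2a_{n-2})(a'_n-a'_{n-2})\,t^n .
$$
Since $|a_n|,|a_n'|\le(n+1)q^{n/2}$, this series converges for $|t|<q^{-1}$. Define numbers $h_n$ by
$$
\sum_nh_nt^n=
\begin{cases}
q\,L(U,\cF_1,t)&(e=1),\\
q\,Z_x(t)\,L(U,\cF_1\otimes\cF_2,t)&(e=2).
\end{cases}
$$

\begin{lem}\label{nonzero}
Let $e=2$. After a constant field extension, $x$ can be chosen so that $\sum_{n\le N}h_nq^{-2n}\ne0$ for all large $N$.
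\end{lem}

{\em Proof.} Write $a=a_1$ and $a'=a_1'$. At $t=q^{-2}$, the term $n=1$ of the sum in $Z_x$ is $aa'q^{-2}$. The term $n=2$ is $-(a'^2-q)q^{-2}+O(q^{-2})$. The terms $n\ge3$ are $O(n^2q^{1-n})$. Hence, with absolute constants,
$$
Z_x(q^{-2})=q\,a'(a'-a)+O(q).
$$
If $\cF_1=\cF_2$, the same expansion gives
$$
q^{-2}Z_x'(q^{-2})=q(a^2-2q)+O(q).
$$

Let $q$ grow through constant field extensions. By \cite{De}, the average of $a'^2$ over the rational points $x$ is $q+O(q^{1/2})$. If $\cF_1\ne\cF_2$, the average of $aa'$ is $O(q^{1/2})$. So for large $q$ we can choose $x$ with $Z_x(q^{-2})\ne0$ if $\cF_1\ne\cF_2$, and with $Z_x'(q^{-2})\ne0$ if $\cF_1=\cF_2$.

By \cite{De} again, the numerator of $L(U,\cF_1\otimes\cF_2,t)$ has no zero with $|t|<q^{-3/2}$. The denominator is $1$ in the first case and $1-q^2t$ in the second. So $\sum h_nt^n$ is meromorphic for $|t|<q^{-1}$ and holomorphic away from $q^{-2}$. At $q^{-2}$ it has either a non--zero value or a simple pole. Accordingly, the partial sums tend to a non--zero limit or grow linearly. \hfill$\Box$

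\subsection{Modularity}

Let $\bar M_i$ be the smooth compactification of the generic fibre of $M_i\to U$. Cuspidal divisors of degree zero on each component are torsion \cite{Ge}. So the cusps define a summand $h^1(\bar M_i)$ which is stable under the Hecke correspondences, and the projection to it kills the cusps.

The sheaf $\cF_i$ corresponds to a cuspidal automorphic representation $\pi_i$ \cite{La}. It has trivial central character and is the Steinberg representation at $\infty_i$. By Drinfeld's reciprocity law \cite{Dr} and Zarhin's theorem, $\Hom(\sM_i,h^1(\bar M_i))\otimes\overline{\Q}_\ell$ is the space of vectors of level $\fn_i$ in the finite part of $\pi_i$. We take the $\fn_i$ large enough for this space to be non--zero.

At $x'$ the representation $\pi_1$ is unramified and generic. Its vectors of level $x'$ therefore contain the Steinberg representation of $GL_2(k)$, on which $W$ has the eigenvalue $q$. Since $\sM_i$ is simple, we obtain maps
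$$
\gamma_i:\sM_i\to h^1(\bar M_i),\qquad\delta_i:h^1(\bar M_i)\to\sM_i,\qquad\delta_i\gamma_i=1,
$$
with $W^*\gamma_1=q\gamma_1$. On the image of $\gamma_i$, the operator $S_\fp^*$ acts as $1$, and $T_\fp(n)^*$ acts as the trace of Frobenius at $\fp$ on $\mathrm{Sym}^n\cF_i$.

With these values, \eqref{euler} becomes the Euler factor of $\cF_1\otimes\cF_2$, by Cauchy's identity. Hence $H_n^*$ acts as $h_n$ on the image of $\gamma_1\otimes\gamma_2$ if $e=2$, and on the image of $\gamma_1$ if $e=1$.

\subsection{Conclusion}

\begin{lem}\label{open}
Let $V$ be a smooth affine threefold over $k$. Let $\Gamma$ be a $3$--cycle on $V\times V$ which is finite over both factors and rationally equivalent to zero. Then $\Gamma^*=0$ on $CH^2(V)$.
\end{lem}

{\em Proof.} By \cite{CP} there is a smooth projective compactification $\bar V$ which dominates a projective closure of $V$. Its boundary $E=\bigcup E_j$ then supports a nef and big divisor $H'$.

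Let $D$ be a divisor supported on $E$ and orthogonal to all curves in $E$. For an ample divisor $H$ we have $D^2H=DH'H=0$. By the Hodge index theorem, $D$ is numerically trivial. It follows by linear algebra that each $\beta\in CH^2(V)$ has an extension $\bar\beta$ with $\bar\beta\cdot E_j=0$ for all $j$: take any extension and correct it by curves in $E$.

The closure of $\Gamma$ is rationally equivalent to $\Gamma_1+\Gamma_2$, with $\Gamma_1$ supported on $E\times\bar V$ and $\Gamma_2$ on $\bar V\times E$. The cycle $\Gamma_1^*\bar\beta$ is supported on $E$. The cycle $\Gamma_2^*\bar\beta$ depends only on the restrictions of $\bar\beta$ to resolutions of the $E_j$. These restrictions are zero--cycles of degree zero on connected smooth projective varieties over a finite field, so they are torsion. Now restrict to $V$. \hfill$\Box$

\medskip
Let $\alpha\in CH^2(\sM_1\otimes\sM_2)$, and let $N$ be large.

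Suppose first that $e=2$. Put $\beta=(\gamma_1\otimes\gamma_2)\alpha$, a zero--cycle on $\bar M_1\times\bar M_2$. Restrict it to the generic fibre of $Y_0$ and take its closure in $Y_0$. Frobenius acts on $CH^2(Y_0)$ as $q^2$. By Theorem \ref{rel} and Lemma \ref{open}, the class
$$
\sum_{j=0}^Nq^{2j}H_{N-j}^*\beta=q^{2N}\Bigl(\sum_{n\le N}h_nq^{-2n}\Bigr)\beta
$$
vanishes on the generic fibre of $Y_0$. So it is supported on the divisors where one coordinate is a cusp, and it is killed by $\delta_1\otimes\delta_2$. By Lemma \ref{nonzero} we get $\alpha=0$.

Suppose now that $e=1$. Then $\sM_2$ is a summand of $h^1(C_0)$ on which Frobenius acts by a scalar $\mu$, with $|\mu|=q^{1/2}$. We may assume that $h^1(C_0)$ is defined by a rational point $o$.

Extend $\beta=(\gamma_1\otimes1)\alpha$ to a class in the $\sM_2$--part of $CH^2(Y_0\times C_0)$. On that part the total Frobenius acts as $q^2$, so the Frobenius of $Y_0$ acts as $q^2/\mu$. Apply Lemma \ref{open} to $V=Y_0\times(C_0\setminus\{o\})$ and to the product of the cycle in Theorem \ref{rel} with the diagonal. Projecting as before, we find
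$$
\Bigl(\sum_{n\le N}h_n(\mu q^{-2})^n\Bigr)\alpha=0 .
$$
By \cite{De}, $L(U,\cF_1,t)$ is a polynomial with no zero in $|t|<q^{-1}$, and $|\mu q^{-2}|=q^{-3/2}$. So the scalar is non--zero for large $N$, and again $\alpha=0$.

This proves \eqref{goal}, and with it Theorem \ref{main}. \hfill$\Box$

\end{document}
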